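\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\an}{\mathrm{an}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Riemann's existence theorem in characteristic $p$]
{Riemann's existence theorem in characteristic $p$ for simple groups}
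\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$G$ be a nonabelian finite simple group. A $G$-Galois cover of curves over
$k$ determines, at each branch point, an action of a subgroup of $G$ on
$k[[z]]$. The existence problem asks which collections of local actions
arise in this way. In characteristic zero it is answered by Riemann's
existence theorem.

We solve this problem in characteristic $p$ outside a bounded range of
genera. More precisely, there is a constant depending only on $G$ and $p$
such that every collection of local actions whose total different exceeds
this constant comes from a connected $G$-cover of the projective line with
no other branch point. The local actions may be tame or wild, they need not
lift to characteristic zero, and each is prescribed up to isomorphism. The
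same holds over any given base curve.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

Let $k$ be an algebraically closed field of characteristic $p>0$. Suppose
that a finite group $G$ acts faithfully on a smooth projective connected
curve $Y$ over $k$, with quotient $X$. The stabilizer of a point $y$ acts
on $\widehat\cO_{Y,y}\simeq k[[z]]$. We would like to know which
collections of such local actions occur. Over $\mathbb C$ a local action is
a conjugacy class in $G$, and Riemann's existence theorem turns the
question into one about generators of $G$. In characteristic $p$ the local
actions have moduli, and no presentation of the fundamental group of an
affine curve is known.

One approach is to lift to characteristic zero. An action lifts when its
local actions do. Local cyclic actions lift by the theorem of Obus and
Wewers \cite{OW} and Pop \cite{Pop14}. For odd $p$, Kalita and Ray
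\cite{KR} lifted the actions of the dihedral group of order $2p^2$, and
Hayashi \cite{Hay} has since treated the order $2p^n$. Every other inertia
group in odd characteristic has local actions that do not lift \cite{CGH}.
Moreover, a cover in characteristic zero often has bad reduction. Thus
lifting alone does not tell us which covers exist.

Several parts of the existence problem have been solved by other means.
Harbater \cite{Ha80} showed that for a $p$-group any local actions can be
glued, and the Katz--Gabber theorem \cite{Katz} extends a single local
action at the cost of a tame branch point. Raynaud \cite{Ra} and Harbater
\cite{Ha94} determined the groups that occur over an affine curve, and Pop
\cite{Pop95} solved the corresponding embedding problems. Their
constructions use a branch point at which the local action is not
controlled. Pries \cite{Pr} showed that the conductors of a given cover can
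be increased. The question of which inertia groups occur when there is one
branch point is Abhyankar's inertia conjecture \cite{Ab}. It has been
proved for particular groups by Bouw and Pries \cite{BP} and by Das
\cite{Da}, among others.

\subsection{Main results}

A \emph{germ} for $G$ over $k$ is a continuous homomorphism $\tau$ from the
absolute Galois group of $k((t))$ to $G$, taken up to conjugation in $G$
and up to continuous $k$-automorphisms of $k((t))$. Equivalently, it is a
faithful action on $k[[z]]$ of a subgroup $I(\tau)\subset G$, up to
conjugation and change of parameter. If $d$ is the different exponent of
this action, we set $\delta(\tau)=d/|I(\tau)|$. A connected $G$-cover
$Y\to X$ whose branch points have germs $\tau_1,\ldots,\tau_r$ satisfies
\begin{equation}\label{eq-RH}
 2g(Y)-2=|G|\Bigl(2g(X)-2+\sum_{i=1}^r\delta(\tau_i)\Bigr).
\end{equation}

\begin{theorem}\label{thm-main}
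Let $G$ be a nonabelian finite simple group and let $p$ be a prime. There
is a constant $c=c(G,p)$ with the following property. Let $k$ be
algebraically closed of characteristic $p$, let $X$ be a smooth projective
connected curve over $k$, and let $\tau_1,\ldots,\tau_r$ be nontrivial
germs for $G$ over $k$ such that
\[
 \delta(\tau_1)+\cdots+\delta(\tau_r)\geq c .
\]
Then there is a connected $G$-Galois cover of $X$ with exactly $r$ branch
points, whose germs are $\tau_1,\ldots,\tau_r$.
\end{theorem}

For $X=\PP^1$, formula \eqref{eq-RH} shows that some lower bound is
necessary, and that the theorem leaves only finitely many genera undecided.
There is no hypothesis on $r$, on the inertia groups or on the relative
sizes of the ramification jumps, and the germs need not be general. The
theorem applies, for instance, to many weakly ramified points with
arbitrary moduli, and to a single point at which only the last jump is
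large. In particular it contains the inertia conjecture for $G$.
Simplicity cannot be dropped, as cyclic groups of order prime to $p$ show.
We do not prescribe the positions of the branch points, and we do not
compute $c$.

The proof has three parts. In Section~\ref{sec-fill} we show that a germ
can be replaced, inside a disc, by copies of any given germs whose inertia
groups normally generate the group. This settles the case of many branch
points. In Section~\ref{sec-null} we show that the same kind of replacement
can be made with no branch point at all, if the cover on the boundary of
the disc is prescribed only modulo a $p$-subgroup. In
Section~\ref{sec-jump} we show that a germ with a large jump absorbs the
resulting error through a change of parameter. The classification of finite
simple groups is used only in the proof of Theorem~\ref{thm-null}, and
hence only when some jump is large.

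The patching constructions follow Harbater \cite{Ha94} and Raynaud
\cite{Ra}. The use of Runge's theorem for covers, and the idea of finding
covers in characteristic $p$ in the stable reduction of a cover in
characteristic zero, are due to Raynaud. The splitting of a wild branch
point in equal characteristic is used in \cite{Pop14}, \cite{Ob} and
\cite[Section~8]{KR}. Unlike the deformations there, ours are allowed to
change the genus.

\section{Preliminaries}

In this section and the next three, $G$ is an arbitrary finite group unless
we say otherwise.

\subsection{Germs}

A $G$-\emph{cover} of a curve is a $G$-torsor over the complement of a
finite set of points. It need not be connected. It \emph{reduces} to a
subgroup $H$ if it is induced from an $H$-cover. We write $u(\tau)$ for the
largest upper jump of a germ $\tau$, with $u(\tau)=0$ if $\tau$ is tame.
Then $\delta(\tau)\leq u(\tau)+1$.

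Fix compatible roots of unity $\zeta_m$ for $p\nmid m$. If $x\in G$ has
order $m$ prime to $p$, let $[x]$ be the germ $y^m=t$ with $x(y)=\zeta_my$.
If $\sigma\in G$ has order $p^n$ and $p\nmid h$, let $[\sigma]_h$ be the
germ given by the Witt equation $\wp(y)=(t^{-h},0,\ldots,0)$ with
$\sigma(y)=y+1$, and set $[\sigma]=[\sigma]_1$. This notation is compatible
with passage to quotients of $G$.

By \cite[Theorem~1.4.1]{Katz}, a germ $\tau$ at $t=0$ extends to an
$I(\tau)$-cover of $\PP^1$ that is \'etale over $\mathbb G_m$ and has a
tame germ $[x^{-1}]$ at infinity. We call it the \emph{Katz--Gabber cover}
of $\tau$, and we call the conjugacy class of $x$ the \emph{tame class} of
$\tau$. If $x$ has order prime to $p$ and normalizes a $p$-group $P$, there
is a germ with inertia group $P\gen x$ and tame class $x$.

Covers of bounded genus of a given curve form a family of finite type, and
a germ of bounded different is determined by a bounded number of
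coefficients of its equation. Hence the existence of a cover, or of a
connected cover, with given germs is a constructible condition on any
parameters involved. In particular, if the germs are defined over $k$ and
such a cover exists over an algebraically closed extension of $k$, then one
exists over $k$.

\subsection{Analytic covers}

Let $F$ be the completed algebraic closure of $k((s))$. We regard curves
over $F$ as Berkovich spaces. A germ $\tau$ over $k$ defines a cover
$\tau^\an$ of the open unit disc $|t|<1$, branched only at zero. We use the
following standard facts. See \cite{CTT} for the local structure of covers.

\begin{enumerate}
\item[(A1)] The \emph{group} of a point is the stabilizer in $G$ of a point
above it. The group $I$ of a point of type $3$ has a normal Sylow
$p$-subgroup with cyclic quotient. Near the point, the cover is induced
from an $I$-cover of an annulus by an annulus.
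\item[(A2)] Let $\xi\in\PP^1$ have type $2$ and group $D$. The kernel $Q$
of the action of $D$ on the residue field is a $p$-group, the \emph{inertia
group} of $\xi$. There is a \emph{residue cover} of $\PP^1_k$ with group
$D/Q$. Let $\tau$ be its germ in some direction at $\xi$. On a thin annulus
in that direction, the cover reduces to $D$ and its quotient by $Q$ is
$\tau^\an$. The group of a point of type $3$ on the skeleton of the annulus
is the preimage of $I(\tau)$.
\item[(A3)] The pullbacks of an \'etale cover by two sufficiently close
maps from an affinoid are isomorphic. For $\tau^\an$ it suffices that
$|\varphi_1/\varphi_2-1|<|\varphi_1|^{u(\tau)}$. In particular $\tau^\an$
splits over the disc $|t-a|<|a|^{1+u(\tau)}$.
\end{enumerate}

The bound in (A3) is Krasner's lemma together with the description of the
Herbrand function by a Newton polygon. Covers glued along annuli over a
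projective curve are algebraic by rigid GAGA.

A \emph{collar} of the closed disc $|t|\leq r$ is an annulus
$r'\leq|t|\leq r$ with $r'<r$.

\begin{definition}
Let $\cT$ be a finite list of germs over $k$. A \emph{filling} of a germ
$\tau$ by $\cT$ is a $G$-cover of a disc $|t|\leq r<1$ that is isomorphic
to $\tau^\an$ on a collar, and whose branch points have the germs listed in
$\cT$.
\end{definition}

The field $F$ has a $k$-automorphism sending $s$ to $s^n$, and this raises
absolute values to the $n$th power. A filling can therefore be made
arbitrarily small. Thus, if $\tau$ has a filling by $\cT$, then in any
cover a branch point with germ $\tau$ can be replaced by branch points with
germs $\cT$, without changing the cover outside a small disc. A connected
cover remains connected. We record three examples.

\begin{enumerate}
\item[(F1)] If $x$ is the tame class of $\tau$, the Katz--Gabber cover
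gives, after rescaling, a filling of $[x]$ by $\tau$.
\item[(F2)] If $x_1,\ldots,x_n$ lie in a cyclic group of order prime to
$p$, a Kummer cover gives a filling of $[x_1\cdots x_n]$ by
$[x_1],\ldots,[x_n]$.
\item[(F3)] There is a filling of $[x]$ by $\cT$ if and only if there is a
cover of $\PP^1$ with germs $\cT$ and $[x^{-1}]$. Here $x=1$ is allowed.
\end{enumerate}

\subsection{Lifting through a $p$-group}

\begin{lemma}\label{lem-runge}
Let $Z$ be a smooth projective connected curve over $F$, let $\cV$ be an
$\Fp$-local system on a dense open $U\subset Z$, and let $A\subset Z$ be an
affinoid. Let $\Sigma\subset Z(F)\setminus A$ be a finite set meeting every
component of $Z\setminus A$. Then
$H^1(U\setminus\Sigma,\cV)\to H^1(A\cap U,\cV)$ is surjective, where
$A\cap U$ is viewed as an open subscheme of $\operatorname{Spec}\cO(A)$.
\end{lemma}

\begin{proof}
Let $W\to Z$ be a Galois cover with group $J$ on which $\cV$ is constant
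with fibre $V$, and set $\cE=(V\otimes\cO_W)^J$. By Artin--Schreier theory,
each of the two groups is the cokernel of $\wp$ on the sections of the
vector bundle $\cE$. By Runge's theorem \cite[Section~3]{Ra}, a meromorphic
section over $A$ with poles outside $U$ is the sum of a section over
$U\setminus\Sigma$ and an arbitrarily small regular section over $A$. A
small section $f$ equals $\wp(-\sum_{n\geq0}f^{p^n})$.
\end{proof}

\begin{lemma}\label{lem-lift}
Let $Q$ be a normal $p$-subgroup of a finite group $H$, and let $Y$ be an
$H/Q$-cover of $\PP^1_F$. Let $A$ be a finite disjoint union of closed
discs and annuli, and fix an $H$-cover of $A$ lifting $Y$.
\begin{enumerate}
\item[(a)] Choose one point in each component of $\PP^1\setminus A$. The
given lift extends to a lift of $Y$ over $\PP^1$ whose only new branch
points outside $A$ are among the chosen points.
\item[(b)] If $A$ contains the branch points of $Y$, the given lift extends
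so that every branch point outside $A$ has germ $[\sigma]$ for some
$\sigma\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $Q$ is elementary abelian. Some lift exists over the
relevant affine curve, since its fundamental group has cohomological
dimension at most one. Over $A$ it differs from the given lift by a class
in $H^1$. Lemma~\ref{lem-runge} proves (a).

For (b), allow outside $A$ only polar parts of the form $v\otimes c/(t-b)$,
with $v\in Q$ and $c\in F$, at distinct points $b$. Such a pole produces
the germ $[v]$. By allowing finitely many of them we make $H^1(\PP^1,\cE)$
vanish. Every polar part at a further point is then realized by a section
with allowed poles elsewhere. Such a polar part is a limit of sums of
allowed ones at nearby points. Hence the approximation in the proof of
Lemma~\ref{lem-runge} can be made with allowed poles.

In general we lift along a chief series. In (b), at each step we add to $A$
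a small disc around each point created earlier. If its germ is
$[\bar\sigma]$, we prescribe there the lift $[\sigma]$, where $\sigma$ is a
preimage of $\bar\sigma$.
\end{proof}

\section{Filling a disc with prescribed germs}\label{sec-fill}

\begin{theorem}\label{thm-fill}
Let $\cU$ be a set of germs for a finite group $G$, and let $M$ be the
normal subgroup generated by their inertia groups. Every germ $\tau$ with
$I(\tau)\subset M$ has a filling by members of $\cU$.
\end{theorem}

Call $\cU$ \emph{saturated} if it contains every germ that has a filling by
members of $\cU$. It suffices to treat saturated sets, so assume that $\cU$
is saturated. A \emph{$\cU$-cover} is a $G$-cover of $\PP^1_F$ all of whose
germs belong to $\cU$. Let $\Omega\subset G$ be the union of the groups of
all points of type $3$ in all $\cU$-covers. This set is stable under
conjugation and under taking powers.

\begin{lemma}\label{lem-omega}
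A germ $\tau$ belongs to $\cU$ if and only if $I(\tau)\subset\Omega$. An
element belongs to $\Omega$ if and only if its $p$-part and its $p'$-part
do.
\end{lemma}

\begin{proof}
Let $\tau\in\cU$. Pull back its Katz--Gabber cover by a tame cyclic map
branched at infinity and at one unramified point. This gives a $\cU$-cover
in which $\tau$ occurs, so $I(\tau)\subset\Omega$.

For the converse we use the following remark.
\begin{quote}
$(*)$ Let $Q$ be a normal $p$-subgroup of $H\subset G$ with
$[\sigma]\in\cU$ for all $\sigma\in Q$, and let $\tau$ be a germ for $H$.
Suppose that a cover of a disc has germs in $\cU$, and that on a collar it
reduces to an $H$-cover equal to $\tau^\an$ modulo $Q$. Then $\tau\in\cU$.
\end{quote}
Indeed, apply Lemma~\ref{lem-lift}(b) to the Katz--Gabber cover of $\tau$
modulo $Q$. Prescribe the given lift on the collar, the lift $\tau^\an$ on
an annulus of larger radius, and any lifts near zero and infinity. Then put
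the given cover inside the collar.

By $(*)$, applied to the wild inertia group, $\tau\in\cU$ as soon as
$[g]\in\cU$ for all $p$-elements and all $p'$-elements $g$ of $I(\tau)$.
Both assertions of the lemma will therefore follow if $[g]\in\cU$ for every
$p$-element or $p'$-element $g\in\Omega$.

Let $g$ fix a point of type $3$ on a $\cU$-cover $Y$. Its image in
$Y/\gen g$ lies in an annulus $A$ over which $Y$ gives a connected
$\gen g$-cover. Embed $A$ in a projective line, and approximate the map
$A\to\PP^1$ by a rational function that is \'etale over the branch points
of $Y$. By (A3), the pullback is a $\cU$-cover that reduces over $A$ to
this $\gen g$-cover. Each side of $A$ is a disc with germs in $\cU$.

If $g$ has order prime to $p$, the cover of $A$ is a Kummer cover. We
obtain $[g']\in\cU$ for a generator $g'$ of $\gen g$, and then $[g]\in\cU$
by (F2). If $g$ is a $p$-element, we argue by induction on its order.
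Shrink $A$ and choose its coordinate so that the quotient of degree $p$ is
$y^p-y=t^{-h}$, with $p\nmid h$ and $|t|<1$. By $(*)$ with $Q=\gen{g^p}$,
we have $[g]_h\in\cU$. Finally take $y^p-y=t^{-1}+\varepsilon t^{-h}$ with
$\varepsilon$ small. Lift it by Lemma~\ref{lem-lift}(b) to a $\gen g$-cover
with germ $[g]_h$ at zero that equals $[g]^\an$ on an annulus. This is a
filling of $[g]$ by members of $\cU$.
\end{proof}

It remains to prove that $\Omega$ is a subgroup. The next lemma removes a
branch point whose jumps are less than one, while keeping an annulus around
it.

\begin{lemma}\label{lem-small}
Let $Y$ be a $G$-cover of $\PP^1_k$ with inertia group $I$ at infinity. Let
$I_0$ be normal in $I$, and suppose that the quotient germ $\bar\tau$ with
group $I/I_0$ has $u=u(\bar\tau)<1$. Then there are a polynomial $f$ over
$F$ and a number $\rho>1$ such that $f$ splits over the disc $|t|<\rho$,
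and the inertia group of $f^*Y$ at infinity is contained in $I_0$.
\end{lemma}

\begin{proof}
Write the extension defined by $\bar\tau$ as $t=T(w)$ with
$T\in k((w^{-1}))$, and let $f_0\in k[w]$ be the polynomial part of $T$.
For $|w|>1$ we have $|f_0-T|\leq1<|T|^{1-u}$. By (A3), the pullback of
$\bar\tau^\an$ by $f_0$ is trivial. Comparing degrees, we see that $f_0$ is
isomorphic to $\bar\tau^\an$ over $|t|>1$. Choose $a\in F$ with $|a|>1$,
and set $f=f_0+a$ and $\rho=|a|^{1-u}$. By (A3), $f_0$ splits over
$|t+a|<\rho$, so $f$ splits over $|t|<\rho$. Near infinity
$|f-T|<|T|^{1-u}$, so $f^*\bar\tau^\an$ is trivial there.
\end{proof}

We note two consequences. The cover $f^*Y$ has an annulus with group $I$,
and its finite germs are among those of $Y$. Hence:
\begin{enumerate}
\item[(S1)] A nontrivial \'etale cover of $\Aff^1_k$ has largest jump at
least one at infinity.
\item[(S2)] If the finite germs of $Y$ belong to $\cU$ and
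$I_0\subset\Omega$, then $I\subset\Omega$.
\end{enumerate}
For (S1), take $I_0=1$ and use that $\PP^1$ is simply connected. For (S2),
use Lemma~\ref{lem-lift}(b) to replace the branch point of $f^*Y$ at
infinity by one tame point and by points with germs $[\sigma]$,
$\sigma\in I_0$.

We now turn to characteristic zero. Let $C$ be the completed algebraic
closure of the fraction field of $W(k)$. Statements (A1) and (A2) hold over
$C$, with a lift of $\tau$ over the annulus in place of $\tau^\an$. A cover
of $\PP^1_C$ has a finite skeleton. Its vertices have type $2$, its leaves
are the branch points and infinity, and the group is constant along each
edge. We orient the skeleton upwards, towards infinity.

Let $\xi\in\Aff^1$ have radius $r(\xi)>0$. Let $R(\xi)\leq r(\xi)$ be the
radius of the largest open disc of radius at most $r(\xi)$, around a
generic point for $\xi$, over which the cover splits. It is the spectral
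radius of convergence of the connection defined by the cover, and
$R(\xi)<r(\xi)$ at a point of type $2$ exactly when its inertia group is
nontrivial. We use the following results.
\begin{enumerate}
\item[(R1)] The function $\log R$ is continuous and piecewise affine in
$\log r$ along paths. Where $R<r$, the sum of its outgoing slopes is at
most zero, and on a disc without branch points it does not increase towards
the boundary. See \cite[Theorem~11.3.2]{Ke} and \cite{Pu}.
\item[(R2)] Suppose that $\xi$ has trivial inertia group and that the
residue cover has largest jump $u$ at infinity. Then $\log R$ has slope
$1-u$ just above $\xi$. See \cite{Ts}.
\end{enumerate}
Call a cover \emph{monotone} on an edge if it is trivial there, or if $R$
does not increase upwards along the edge. A cover branched at infinity is
not monotone on the last edge. Indeed it is a Kummer cover near infinity,
so $R/r$ is constant.

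\begin{lemma}\label{lem-monotone}
Let a Galois cover be given over a vertex $\xi$ and over the edges and
discs adjacent to it. If it is monotone on all edges below $\xi$, it is
monotone on the edge above $\xi$.
\end{lemma}

\begin{proof}
If the inertia group of $\xi$ is nontrivial, then the cover is nontrivial
on every edge below $\xi$. Thus all downward slopes of $\log R$ are
nonnegative, and by (R1) the upward slope is at most zero.

If the inertia group is trivial, then $R(\xi)=r(\xi)$. This exceeds the
value of $R$ at every lower point, so the cover is trivial on the lower
edges. The residue cover is therefore \'etale over $\Aff^1_k$. Either it is
trivial, or the upward slope is at most zero by (S1) and (R2).

In both nontrivial cases, (R1) shows that $\log R$ is concave along the
upper edge. Hence it never increases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fill}]
We prove that $\Omega$ is a subgroup by induction on $|G|$. If $H$ is a
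proper subgroup, the germs for $H$ that induce members of $\cU$ form a
saturated set. By Lemma~\ref{lem-omega} and induction,
\begin{equation}\label{eq-local}
 \Omega\cap H\text{ is a normal subgroup of }H\text{ whenever }H\ne G.
\end{equation}
We may thus assume that $\Omega$ generates $G$, and we must show that
$\Omega=G$. If $G$ is cyclic of order prime to $p$, this follows from (F2).

Suppose that $G$ is a $p$-group. Choose $\sigma_i\in\Omega$ forming a basis
of the Frattini quotient, and distinct points $b_i\in k$. By \cite{Ha80}
there is a $G$-cover with germ $[\sigma_i]$ at $b_i$, and no other branch
point, whose Frattini quotient is
$\wp(y)=\sum_i\sigma_i\otimes\kappa/(t-b_i)$. Take $|\kappa|>1$. The
inertia group of the Gauss point then maps onto the Frattini quotient, so
it equals $G$. Nearby points of type $3$ have group $G$.

Suppose next that $G$ is not a $p$-group but has a minimal normal subgroup
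$V$ that is a $p$-group. By induction, every germ for $G/V$ has a filling
by images of members of $\cU$. If $V\subset\Omega$, we lift these fillings
by Lemma~\ref{lem-lift}(b) and obtain $\Omega=G$. Otherwise
$V\cap\Omega=1$ by \eqref{eq-local}, and we derive a contradiction.

A $p$-element $g\in\Omega$ centralizes $V$, by \eqref{eq-local} for
$H=V\gen g$. Let $x\in\Omega$ have order $m$ prime to $p$. If $x$ acted
nontrivially on $V$, an eigenvector $w\in V\otimes k$ would give a cover
$y^m=t$, $\wp(v)=wy^n$ with $0<n<m$ and with germ $[x]$ at zero. Its jump
at infinity is less than one, so (S2) would give $V\cap\Omega\ne1$. Hence
$V$ is central.

Consider a $G/V$-cover whose germs are images of members of $\cU$. It lifts
to a $G$-cover with the same branch locus. Since $V$ is central, we can
adjust the germs of the lift independently by an Artin--Schreier equation
with prescribed polar parts. Thus it lifts to a $\cU$-cover. It follows
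that $\Omega V=G$. For a Sylow $p$-subgroup $S$ we get $S=V\times T$, where
$T=S\cap\Omega$. Since $\Omega$ is stable under conjugation, elements of
$S$ that are conjugate in $G$ are congruent modulo $T$. By the focal
subgroup theorem, $S\to S/T$ extends to $G$. The extension is nontrivial
and kills $\Omega$, which is the desired contradiction.

In the remaining case $G$ has no nontrivial normal $p$-subgroup and is not
cyclic. Let $g\in G$, and write $g^{-1}=g_1\cdots g_n$ with $g_i\in\Omega$.
By Riemann's existence theorem there is a $G$-cover of $\PP^1_C$ with
inertia generators $g_1,\ldots,g_n$ at finite points and $g$ at infinity.
The group $I_e$ of an edge $e$ is a proper subgroup, by (A1). Let $Y_e$ be
the quotient by $I_e\cap\Omega$ of the $I_e$-cover over $e$. We claim that
$Y_e$ is monotone for every $e$. It is trivial on the edges that end at
finite branch points. Let $\xi$ be a vertex with group $D$, and assume the
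claim for the edges below $\xi$.

If $D\ne G$, apply Lemma~\ref{lem-monotone} to the quotient of the
$D$-cover by $D\cap\Omega$. On each adjacent edge this quotient is induced
from $Y_e$.

If $D=G$, then the inertia group of $\xi$ is trivial. As in the proof of
Lemma~\ref{lem-monotone}, $Y_e$ is trivial on the lower edges. So the
residue cover is a $G$-cover of $\PP^1_k$ whose finite germs belong to
$\cU$. Let $I$ be its inertia group at infinity. By (S2), the quotient germ
with group $I/(I\cap\Omega)$ is trivial or has largest jump at least one.
By (R2) and concavity, $Y_e$ is monotone on the upper edge.

This proves the claim. On the last edge it gives $g\in\Omega$.
\end{proof}

\section{Discs without branch points}\label{sec-null}

Let $P$ be a $p$-subgroup of $G$, with normalizer $N(P)$.

\begin{definition}
A germ $\tau$ for $N(P)/P$ is \emph{$P$-null} if there is an \'etale
$G$-cover of a disc that reduces on a collar to an $N(P)$-cover whose
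quotient by $P$ is $\tau^\an$.
\end{definition}

As with fillings, the disc can be made arbitrarily small. We use such discs
through the following construction, which we call \emph{insertion}. Let $Y$
be an $N(P)/P$-cover of $\PP^1_F$. Let finitely many disjoint closed discs
in $\Aff^1$ carry $G$-covers that reduce on collars to lifts of $Y$. Apply
Lemma~\ref{lem-lift}(a) to the collars, choosing infinity and a point
inside each disc. We obtain a $G$-cover of $\PP^1$ that agrees with the
given covers on the discs. Outside the discs it lifts $Y$, and its only
possible new branch point is infinity.

By insertion, the $P$-null germs form a saturated set.
Theorem~\ref{thm-fill} therefore gives a normal subgroup $N_0(P)$ of
$N(P)$, containing $P$, such that
\[
 \tau\text{ is $P$-null}\quad\Longleftrightarrow\quad
 I(\tau)\subset N_0(P)/P .
\]

\begin{theorem}\label{thm-null}
If the conjugates of $P$ generate $G$, then $N_0(P)=N(P)$.
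\end{theorem}

We first compare the groups $N_0(P)$ for different $P$.

\begin{lemma}\label{lem-transitive}
If $Q$ is a $p$-group with $P\subset Q\subset N_0(P)$, then
$N_0(Q)\cap N(P)\subset N_0(P)$.
\end{lemma}

\begin{proof}
Let $g\in N_0(Q)\cap N(P)$, set $H=Q\gen g$, and let $\tau$ be a germ with
inertia group $P\gen g/P$. There is an \'etale cover of a disc that reduces
on a collar to an $H$-cover equal to $\tau^\an$ modulo $Q$. By
Lemma~\ref{lem-lift}(b), the quotient of this $H$-cover by $P$ can be
joined to $\tau^\an$ on a larger annulus, using branch points with germs
$[\sigma]$, $\sigma\in Q/P$. These germs are $P$-null. Insert \'etale discs
at these points, together with the original disc. Thus $\tau$ is $P$-null.
\end{proof}

\begin{lemma}\label{lem-reduce}
Suppose that $N_0(Q)=N(Q)$ for all $p$-subgroups $Q\supset P$. Let a
$G$-cover of $\PP^1_F$ have a $p$-group as inertia group at infinity. Then
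it can be changed outside a large disc, without new branch points, so that
this inertia group is contained in $P$.
\end{lemma}

\begin{proof}
Choose a chain $P=Q_0\lhd Q_1\lhd\cdots\lhd Q_n$ ending in a Sylow
subgroup. Suppose that the cover reduces to $Q_{i+1}$ on the collar of a
large disc. By Lemma~\ref{lem-lift}(b), its quotient by $Q_i$ extends to a
cover of $\PP^1$ that has germs of the form $[\sigma]$ and is unramified at
infinity. These germs are $Q_i$-null. Insertion gives inertia in $Q_i$ at
infinity.
\end{proof}

The next lemma uses the monodromy of a cover to move poles into the
direction of $P$.

\begin{lemma}\label{lem-push}
Let $P\subset L\subset G$, and let $Q$ be a normal $p$-subgroup of $L$.
Suppose that $P\cap Q$ is normal in $Q$ and that its $L$-conjugates
generate $Q$. Suppose that there is a connected $L/Q$-cover $Y$ of
$\PP^1_F$ with inertia in $PQ/Q$ at infinity and with $Q$-null germs
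elsewhere. Then $Q\cap N(P)\subset N_0(P)$.
\end{lemma}

\begin{proof}
Let $\sigma\in Q\cap N(P)$ and $H=P\gen\sigma$. Then
$H/(P\cap Q)=PQ/Q\times H/P$. Let $\Delta$ be a small closed disc around
infinity, and set $\Delta^*=\Delta\setminus\{\infty\}$. Choose an \'etale
$H/P$-cover of $\Delta$ that equals $[\sigma]^\an$ on an annulus, with the
pole on the side away from infinity. A rescaled Katz--Gabber cover has this
property. Together with $Y$, it defines an $H/(P\cap Q)$-cover $\theta_1$
of $\Delta^*$. The finite germs of $Y$ are $Q$-null, so we also have lifts
of $Y$ to $L$ on the collars $A_j$ of small \'etale discs around the finite
branch points. Let $U$ be the complement of these points in $\Aff^1$.

We shall lift $Y$ to an \'etale $L$-cover of $U$ that agrees with the given
lifts on the $A_j$, and that is induced over $\Delta^*$ from an $H$-cover
lifting $\theta_1$. Putting in the \'etale discs then shows that $[\sigma]$
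is $P$-null.

Set $Q_1=Q$ and $Q_{i+1}=Q_i^p[Q_i,Q]$. Suppose that the lift has been
constructed modulo $Q_i$, together with an $H/(P\cap Q_i)$-cover $\theta_i$
inducing it over $\Delta^*$. Set $V=Q_i/Q_{i+1}$, and let $V_0$ be the
image of $P\cap Q_i$ in $V$. The $L$-conjugates of $V_0$ generate $V$. This
follows by induction on $i$, since a conjugate of $P\cap Q$ is stable under
$p$th powers and under commutators with $Q$. Choose any lift of the global
cover modulo $Q_{i+1}$, and any lift $\theta_{i+1}$ of $\theta_i$. These
choices can be corrected provided that
\[
 H^1(U,\cV)\oplus H^1(\Delta^*,\cV_0)\longrightarrow
 H^1(\Delta^*,\cV)\oplus\bigoplus_jH^1(A_j,\cV)
\]
is surjective. Here $\cV$ and $\cV_0$ are the twists of $V$ and $V_0$ by
$Y$.

Let $\pi\colon Z\to\PP^1$ be the quotient of $Y$ by $PQ/Q$. Then $\cV_0$ is
defined on all of $\pi^{-1}(U)$, and there is a surjection
$\pi_*\cV_0\to\cV$. It is surjective on $H^1$ over $\Delta^*$ and over each
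$A_j$, since $H^2$ vanishes. One component $\Delta_0$ of $\pi^{-1}(\Delta)$
maps isomorphically to $\Delta$, and it contributes the summand
$H^1(\Delta^*,\cV_0)$. Let $A$ be the union of the other components and the
sets $\pi^{-1}(A_j)$. Since $Z$ is connected and the discs are small, each
component of $Z\setminus A$ contains a point outside $\pi^{-1}(U)$. Now
apply Lemma~\ref{lem-runge} to $\cV_0$ and $A$.
\end{proof}

To treat Sylow subgroups, we need covers in which the wild branch points
are joined by paths with nontrivial inertia.

\begin{lemma}\label{lem-deep}
Given a Galois cover of $\PP^1_k$, there is a cover of $\PP^1_F$ with the
same germs and with the following properties. Its branch points lie in
distinct residue classes. Every point of type $2$ on the path from a wild
branch point to the Gauss point, including the Gauss point, has nontrivial
inertia group.
\end{lemma}

\begin{proof}
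Consider the tuples $(b_i,\lambda_i)$ for which there is a cover equal to
$\tau_i^\an$ near $b_i$ in a parameter $t_i=\lambda_i(t-b_i)+\cdots$. They
form a constructible set. By (A3), we may change the given cover in each
residue disc by an affine substitution congruent to the identity. So the
set is Zariski dense. It therefore contains a tuple with $|b_i|\leq1$,
$|b_i-b_j|=1$ for $i\ne j$, and $|\lambda_i|<1$.

For $0<\rho\leq1$, let $\beta(\rho)$ be minus the logarithm of the
different above the point of radius $\rho$ centred at $b_i$. For small
$\rho$ it equals $-\frac{d-e+1}{e}\log(|\lambda_i|\rho)$, where $d$ and $e$
are the different exponent and the degree of $\tau_i$. By the
Riemann--Hurwitz formula for wide open domains \cite[Section~6]{CTT}, the
increase of the slope of $\beta$ between two radii is a positive multiple
of minus the Euler characteristic of the preimage of the annulus between
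them. Every component of the preimage has at least two ends, so $\beta$ is
convex in $\log\rho$. If $\tau_i$ is wild, then $d>e-1$ and hence
$\beta>0$ on $(0,1]$.
\end{proof}

\begin{lemma}\label{lem-sylow}
Theorem~\ref{thm-null} holds when $P$ is a Sylow subgroup $S$.
\end{lemma}

\begin{proof}
A \emph{cell} over a $p$-subgroup $Q$ is an $N(Q)/Q$-cover of $\PP^1_k$
with some marked points, such that all unmarked points have $Q$-null germs.
A marked point has a \emph{label} $(Q',y)$, taken up to conjugation in $G$.
Here $Q'/Q$ is its wild inertia group and $y\in N(Q')/Q'$ is its tame
class. A \emph{tree} is a finite tree of cells, each edge of which joins
marked points with labels $(Q',y)$ and $(Q',y^{-1})$. The other marked
points are its \emph{leaves}. The following two moves preserve the labels
of the leaves.

First, two cells over $Q$ joined by an edge with $Q'=Q$ can be merged into
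one cell, by (F3).

Second, a cell over $Q$ whose marked points are all wild can be replaced by
a tree of cells over groups strictly containing $Q$. Apply
Lemma~\ref{lem-deep}, and consider the paths from the marked points to the
Gauss point. Subdivide them so that the group is constant along each edge.
A vertex $\xi$ has inertia group $Q_\xi/Q\ne1$. Take its residue cover, and
mark the directions along the paths. The labels match by (A2). Any other
direction is a disc whose germs are $Q$-null. Insertion makes it \'etale,
so by (A2) the germ of the residue cover in that direction is $Q_\xi$-null.

Let $x\in N(S)$ have order prime to $p$. By Theorem~\ref{thm-fill}, (F1)
and (F3), there is a $G$-cover of $\PP^1_k$ with one branch point of
inertia group $S\gen x$ and tame class $x$, all other branch points having
inertia group $S$. Mark all branch points. This is a cell over the trivial
group, with one leaf $(S,x)$ and other leaves $(S,1)$.

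Given a tree with these leaves, merge as far as possible the cells whose
group $Q$ has least order. If $Q$ is not a Sylow subgroup, all marked
points of the merged cells are wild, and the second move increases the
least order. Eventually all cells lie over Sylow subgroups, and they merge
into one. This is an $N(S)/S$-cover with one germ $[x]$, all other germs
being $S$-null. By (F3), $x\in N_0(S)$.
\end{proof}

Recall that $P\subset S$ is \emph{weakly closed} if no other conjugate of
$P$ lies in $S$. It is \emph{strongly closed} if no element of $P$ is
conjugate to an element of $S\setminus P$. We use the following consequence
of the theorems of Foote \cite{Fo} and of Flores and Foote \cite{FF}.

\begin{theorem}[Flores--Foote]\label{thm-FF}
Let $P$ be a strongly closed proper subgroup of a Sylow $p$-subgroup $S$,
and suppose that its conjugates generate $G$. Suppose that $P$ contains a
Sylow $p$-subgroup of no nontrivial normal subgroup of $G$. Then $G$ has a
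nonabelian simple subnormal subgroup $K$ with $1\ne P\cap K\ne S\cap K$. If
$G$ is itself simple, one of the following holds.
\begin{enumerate}
\item $G$ is of Lie type and Lie rank one in characteristic $p$.
\item $G$ is of Lie type in another characteristic, $S$ is homocyclic
abelian, and $P$ is the subgroup of $S$ killed by a power of $p$.
\item $P=Z(S)$ has order $p$, and either $p=3$ and $G$ is $J_2$ or $G_2(q)$
with $3\nmid q$, or $p=5$ and $G$ is $HS$, $McL$, $Co_2$ or $Co_3$, or
$p=11$ and $G=J_4$.
\item $G=J_3$, $p=3$, and $P$ is $Z(S)$ or the elementary abelian group
$\Phi(S)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-null}]
Take a counterexample with $|G|$ minimal, and then with $|P|$ maximal. Let
$S\supset P$ be a Sylow subgroup. By Lemma~\ref{lem-sylow}, $P\ne S$.

\smallskip\noindent
\emph{Step 1. The group $N_0(P)/P$ has order prime to $p$.}
Otherwise a Sylow subgroup $T$ of $N_0(P)$ is larger than $P$, so
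$N_0(T)=N(T)$. By Lemma~\ref{lem-transitive}, $N_0(P)$ contains
$N(T)\cap N(P)$. The Frattini argument gives $N_0(P)=N(P)$.

\smallskip\noindent
\emph{Step 2. The group $P$ is weakly closed.}
Let $P$ be normal in a $p$-group $Q_0$, and let $Q$ be generated by the
conjugates of $P$ under $L=N(Q_0)$. If $Q\ne P$, all germs for $L/Q$ are
$Q$-null. Lemma~\ref{lem-push}, applied to any connected $L/Q$-cover
defined over $k$ and unramified at infinity, then contradicts Step~1. Thus
$N(Q_0)\subset N(P)$. Since normalizers grow in $p$-groups, $P$ is normal
in every $p$-group that contains it, and in the normalizer of that group.
Alperin's fusion theorem \cite{Al} gives the assertion. In particular $P$
is normal in $S$.

\smallskip\noindent
\emph{Step 3. Let $K\ne G$ be a subgroup generated by the $K$-conjugates of
$P\cap K$, and suppose that $S\cap K$ is a Sylow subgroup of $K$. Then
$S\cap K\subset P$.}
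Let $\sigma\in S\cap K$. By minimality, $[\sigma]$ is $(P\cap K)$-null for
$K$. The same disc shows that it is $P$-null for $G$. By Step~1,
$\sigma\in P$.

\smallskip\noindent
\emph{Step 4. The group $P$ is strongly closed.}
Otherwise choose $Q\subset S$ of maximal order for which there is $g\in G$
with $Q^g\subset S$ and $(Q\cap P)^g\ne Q^g\cap P$. By Alperin's theorem we
may assume that $g\in L=N(Q)$ and that $S\cap L$ is a Sylow subgroup of
$L$. By Step~2, $P\not\subset Q$. Hence $P_0=P\cap L$ is not contained in
$Q$. Let $K$ be generated by the $L$-conjugates of $P_0$. The group
$N_L(S\cap K)$ normalizes $Q(S\cap K)$, which is larger than $Q$. So it
normalizes the intersection $P_0$ of this group with $P$. Since
$L=K\,N_L(S\cap K)$, the $K$-conjugates of $P_0$ generate $K$.

If $K\ne G$, Step~3 gives $Q\cap P=Q\cap K$. This group is normal in $L$,
contrary to the choice of $g$. If $K=G$, then $Q$ is normal in $G$. Let
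$Q'$ be generated by the conjugates of $Q\cap P$. Then
$1\ne Q'\not\subset P$. By Raynaud's theorem \cite{Ra} and Abhyankar's
lemma, there is a connected \'etale $G/Q'$-cover of $\Aff^1$ with a
$p$-group as inertia group at infinity. By minimality and
Lemma~\ref{lem-reduce}, we may take the inertia group inside $PQ'/Q'$.
Lemma~\ref{lem-push} now gives $Q'\subset N_0(P)$, contrary to Step~1.

\smallskip\noindent
\emph{Step 5. The group $G$ is simple.}
Suppose that $P$ contains a Sylow subgroup of a normal subgroup $M\ne1$.
Take $\sigma\in S\setminus P$ and set $H=P\gen\sigma$. Then $H$ is a Sylow
subgroup of $HM$, and $H/P=HM/PM$. By minimality, $[\sigma]$ is
$PM/M$-null for $G/M$. The corresponding cover of a disc extends to an
\'etale cover of $\Aff^1_F$, by Lemma~\ref{lem-lift}(a). It lifts to a
$G$-cover, since $\pi_1(\Aff^1_F)$ is projective. After a pullback by
$t\mapsto t^m$ with $p\nmid m$, the group of a point of type $3$ on the
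collar is a $p$-subgroup of $HM$. We may conjugate it into $H$. Thus the
pullback of $[\sigma]$ is $P$-null, contrary to Step~1. The assertion now
follows from Theorem~\ref{thm-FF} and Step~3.

\smallskip\noindent
\emph{Step 6. Distinct Sylow $p$-subgroups of $G$ intersect trivially.}
This holds in case (1) of Theorem~\ref{thm-FF}, and it holds by Blau's
theorem \cite{Bl} when $S$ is cyclic. In the other cases there is a proper
quasisimple subgroup $K$ contradicting Step~3.

In case (2) it suffices that $K$ contain an element of maximal order in
$S$. We use the description of $S$ by cyclotomic tori
\cite[Section~4.10]{GLS}. For a classical group, take the classical group
of a proper subspace carrying one cyclic factor of $S$. For an exceptional
group, the relevant cyclotomic factor occurs at least twice in the order
polynomial. It then occurs in a subgroup of type $A_1$, $A_2$, ${}^2A_2$,
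$B_2$, ${}^2B_2$, $A_4$, ${}^2A_4$, ${}^2D_4$ or ${}^3D_4$. In case (3)
take $K=\mathrm{PSU}_3(p)$. The centre of its Sylow subgroup is $Z(S)$. In
case (4) take $K=\mathrm{PSL}_2(19)$. Its Sylow $3$-subgroup is cyclic of
order nine, and the cube of a generator lies in $Z(S)$. For the sporadic
groups see \cite{Atlas}.

\smallskip\noindent
\emph{Step 7. The contradiction.}
By Steps~2 and~6, $N=N(P)$ equals $N(S)$, and every subgroup with a
nontrivial normal $p$-subgroup lies in a unique conjugate of $N$. Set
$\bar N=N/N_0(P)$.

Consider an \'etale $G$-cover of $\Aff^1_k$ with inertia group $I\subset N$
at infinity. We claim that the induced germ for $\bar N$ is trivial or has
largest jump at least one. Otherwise Lemma~\ref{lem-small} gives an \'etale
cover of $\Aff^1_F$ that reduces to $I$ over the connected set $|f|>1$. The
induced $\bar N$-cover is nontrivial on some annulus and trivial near
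infinity. On the path from this annulus to infinity, let $\xi$ be the last
point with nontrivial group in $\bar N$. The inertia group of $\xi$ lies in
$N_0(P)$, and hence in $P$ by Step~1. The residue $\bar N$-cover is
ramified in some direction away from infinity. By (A2), this direction
gives a $P$-null germ whose inertia group is not contained in $N_0(P)/P$.
This is absurd, and the claim follows.

Take $g\in S\setminus P$, and write $g^{-1}$ as a product of nontrivial
elements $g_i$ of conjugates of $P$. Consider a $G$-cover of $\PP^1_C$ with
inertia generators $g_i$ at integral points in distinct residue classes,
and $g$ at infinity. Every vertex in the convex hull of the branch points
has nontrivial inertia group. Indeed, one of the discs at such a vertex
contains exactly one branch point. If the inertia group were trivial, the
local Riemann--Hurwitz formula \cite[Section~5]{Kato} would force the index
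of that point to be prime to $p$.

Consider the largest connected set of vertices with nontrivial inertia
group that contains these vertices. Over it and its adjacent edges and
discs, the cover reduces to $N$, and so gives an $\bar N$-cover. This cover
is trivial on the edges ending at finite branch points. Any other edge
leaving the set downwards ends at a vertex with trivial inertia group and
with no branch point below it. By purity, the residue cover there is
\'etale over $\Aff^1_k$. By the claim and (R2), the $\bar N$-cover is
monotone on that edge. Lemma~\ref{lem-monotone} now shows that it is
monotone on the last edge. Thus $g\in N_0(P)$, contrary to Step~1.
\end{proof}

We shall use Theorem~\ref{thm-null} in the following form.

\begin{proposition}\label{prop-root}
Let $G$ be nonabelian and simple, and let $Z\ne1$ be a $p$-subgroup. Let
$x\in N(Z)$ and $x_1,\ldots,x_n\in G$ have order prime to $p$. There is a
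connected $G$-cover of $\PP^1_k$ whose finite germs are
$[x_1],\ldots,[x_n]$, and whose germ at infinity is a germ for $Z\gen x$
equal to $[x]$ modulo $Z$.
\end{proposition}

\begin{proof}
Theorem~\ref{thm-null} applies to every nontrivial $p$-subgroup. We may
assume that each $x_i\ne1$. By Theorem~\ref{thm-fill}, there is a cover
with one germ $[x_i]$ and with all other branch points wild.
Lemma~\ref{lem-deep} gives a disc whose only germ is $[x_i]$, on whose
collar the cover reduces to a group $Q\gen y$. Here $Q\ne1$ is a $p$-group
and $y$ has order prime to $p$. Modulo $Q$ the collar extends to a Kummer
cover with one finite branch point outside the disc, unramified at
infinity. The germ at that point is $Q$-null. Insertion and
Lemma~\ref{lem-reduce} give a disc whose only germ is $[x_i]$ and whose
collar reduces to $Z$. In the same way, Raynaud's theorem and
Lemma~\ref{lem-reduce} give a connected \'etale cover of a disc whose
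collar reduces to $Z$.

Take the Kummer cover for $N(Z)/Z$ with germs $[x^{-1}]$ at zero and $[x]$
at infinity. Insert an \'etale disc at zero, and insert the preceding discs
at unramified points. Then specialize from $F$ to $k$.
\end{proof}

\section{Germs with a large jump}\label{sec-jump}

Proposition~\ref{prop-root} does not control the germ at infinity. We now
show that this germ can be replaced by any given germ with a large jump,
for a suitable choice of $Z$.

\begin{proposition}\label{prop-jump}
For every $h$ there is $u_0$, depending only on $G$, $p$ and $h$, with the
following property. Let $\tau$ be a germ with $u(\tau)\geq u_0$. Then there
are a $p$-subgroup $Z\ne1$ and an element $x\in N(Z)$ in the tame class of
$\tau$ such that every germ for $Z\gen x$ that equals $[x]$ modulo $Z$, and
has jumps at most $h$, has a filling by the single germ $\tau$.
\end{proposition}

Let $x$ have order $m$ prime to $p$ and normalize an elementary abelian
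$p$-group $V$. A germ for $V\gen x$ equal to $[x]$ modulo $V$ is given by
$y^m=t$ and $\wp(v)=f$, where $f\in V\otimes k[y^{-1}]$ is invariant under
$x$. We call it \emph{monomial of degree $n$} if $f=wy^{-n}$, with
$0\ne w\in V\otimes k$ and $p\nmid n$. Proposition~\ref{prop-jump} follows
by composing the fillings in the next two lemmas.

\begin{lemma}\label{lem-monomial}
The conclusion of Proposition~\ref{prop-jump} holds for a monomial germ of
degree $n>h|G|^2$.
\end{lemma}

\begin{proof}
Let $Z$ be the least subspace of $V$ with $w\in Z\otimes k$. It is stable
under $x$. The conjugates $w^{(1/p^i)}$ with $0\leq i<\dim Z$ are
eigenvectors of $x$, and they span $Z\otimes k$. Let $f(y)$ define the germ
to be filled. We may take its degree at most $mh$. Choose $\kappa\in F$
with $|\kappa|>1$. Then $f(y/\kappa)$ is a sum of invariant terms
$c\,w^{(1/p^i)}y^{-\nu}$. Such a term is congruent to
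$c^{p^i}w\,y^{-\nu p^i}$ modulo the image of $\wp$. Hence
$f(y/\kappa)\equiv w\,g(y)$, where $g$ is a polynomial in $y^{-1}$ of degree
less than $n$, with exponents congruent to $n$ modulo $m$.

Consider $\wp(v)=w(y^{-n}+g)$. The substitution $y'=y(1+y^ng)^{-1/n}$
commutes with $x$ and shows that the germ at zero is the given monomial
germ. For $1<|y|<|\kappa|$ the term $wy^{-n}$ is small, and the cover is
the one defined by $f(y/\kappa)$.
\end{proof}

\begin{lemma}\label{lem-parameter}
Given $n_1$, if $u(\tau)$ is sufficiently large in terms of $G$, $p$ and
$n_1$, then some monomial germ of degree greater than $n_1$, with the same
tame class as $\tau$, has a filling by $\tau$.
\end{lemma}

\begin{proof}
Set $K=k((t))$, $I=I(\tau)$ and $u=u(\tau)$. There are at most $|G|$ jumps.
So we can choose integers $j<j'$, with $j'$ as large as we wish in terms of
$j$ and $n_1$, such that no jump lies in $[u-j',u-j)$. Both can be bounded
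independently of $\tau$, and we take $u$ large in terms of $j'$. Below,
$O(1)$ denotes a quantity bounded in terms of $G$, $j$ and $n_1$.

Let $V=I^{u-j}$. The lower jumps of $V$ are within $|G|j$ of the last one.
We have $[I_a,I_b]\subset I_{a+b}$ and $(I_a)^p\subset I_{pa}$ for the lower
numbering. Hence $V$ is elementary abelian, of rank $r$ say, and $I^v$
centralizes $V$ for $v>|G|j$. Let $\cV$ be the twist of $V$ by the
Katz--Gabber cover of $\tau$. It is trivialized by a curve of genus $O(1)$.
So the vector bundle $\cE$ from the proof of Lemma~\ref{lem-runge} has
degree and cohomology of size $O(1)$.

\emph{Changes of parameter.} Say that an automorphism $\varphi$ of $K$ has
level $i$ if $\varphi(t)/t-1$ has order $i$. By Krasner's lemma, if $i$
exceeds the jumps of an extension, then $\varphi$ lifts to it canonically.
Let $U$ be the group of automorphisms of level greater than $u-j'$, modulo
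those of level greater than $u$. It has coordinates $a_i$, given by
$\varphi(t)=t(1+\sum a_it^i)$. For $\varphi\in U$, the homomorphisms $\tau$
and $\varphi^*\tau$ agree modulo $V$. They differ by a class
$c(\varphi)\in H^1(K,\cV)$, and $c$ is a crossed homomorphism.

Let $K_1=k((z))$ be the fixed field of $V$. Let $e$ be its degree over $K$
and $\psi$ its Herbrand function. The $V$-extension of $K_1$ is given by
some $\Phi\in V\otimes K_1$ with pole order $\psi(u)$ prime to $p$. If
$\varphi$ has level $i$, its lift $\varphi_1$ has level $\psi(i)$, with
leading coefficient a nonzero multiple of $a_i$. The restriction of
$c(\varphi)$ to $K_1$ is the class of $\varphi_1\Phi-\Phi$. This function
has pole order $\psi(u)-\psi(i)=e(u-i)<ej'$.

It follows that, on the ramification subgroup of $\Gal(K^{\rm sep}/K)$ with
upper index $B=|G|j'+1$, the cocycle $c(\varphi)$ factors through
$\Gal(K_1/K)$. It therefore vanishes there for all $\varphi$ in a subgroup
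$U_0$ of finite index. Since $u-j'>B$, the group $U$ fixes the classes in
$c(U_0)$. Thus $c$ is a homomorphism on $U_0$.

Choose a coordinate of $\Phi$ with pole order $\psi(u)$, and write the
corresponding coordinate of $\varphi_1\Phi-\Phi$ as $\sum c_\nu z^{-\nu}$.
If $c(\varphi)=0$, then
\[
 c_\nu+c_{\nu/p}^p+c_{\nu/p^2}^{p^2}+\cdots=0
 \quad\text{for }\nu\geq ej'/p ,
\]
where terms with nonintegral index are omitted. For $\nu=e(u-i)$, the linear
parts of these equations are triangular in the $a_i$. Hence the kernel of
$c$ has codimension at least $(1-1/p)j'-1$.

\emph{Global equations.} A class in $c(U_0)$ splits over an extension with
jumps at most $B$. Such an extension has an element of trace one and
$t$-adic valuation at least $-B-1$. By the usual formula for a coboundary,
the class is represented by a local section of $\cE$ with pole order at
most $D=p(B+1)$. Let $E$ be the space of global sections of $\cE$ with a
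pole of order at most $D$ at zero and a zero at infinity. It embeds in
$t^{-D}\cE/t\cE$ with codimension $O(1)$. Let $\Lambda\subset E$ consist of
the sections whose class at zero lies in $c(U_0)$. This is a constructible
subgroup, hence a closed one. The image under $\wp$ of the local sections
with pole order at most $D/p$ has dimension at least $rD/p-O(1)$. Therefore
\[
 \dim\Lambda\geq rD/p+(1-1/p)j'-O(1).
\]

Over $|t|>1$ the Katz--Gabber cover reduces to $y^m=t$, with group $\gen x$
for some $x$ in the tame class. There a section $f\in E$ has an expansion
$\sum_{n>0}f_ny^{-n}$. Each $f_n$ lies in an eigenspace of $V\otimes k$
that depends on $n$ modulo $m$, and the dimensions of these $m$ eigenspaces
add up to $r$. Counting zeros and poles shows that $f$ is determined by the
$f_n$ with $n\leq mD$. Impose $f_n=0$ for $n\leq n_1$, and for all
$n\leq mD$ divisible by $p$. These are $rD/p+O(1)$ linear conditions. As
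$j'$ is large, they cut out a subgroup of $\Lambda$ of positive dimension.
It receives a nonzero homomorphism $a\mapsto f(a)$ from $\mathbb G_a$.

Each $f_n(a)$ is an additive polynomial, so its degree is a power of $p$ if
it is nonzero. Choose $n$ maximizing $(\deg f_n)/n$. Then $n\leq mD$, since
the later coefficients are linear combinations of the earlier ones. Thus
$n>n_1$ and $p\nmid n$, and so $n$ is unique. Let $wa^q$ be the leading
term of $f_n(a)$.

Take $a\in F$ with $|a|>1$, and twist the Katz--Gabber cover by $f(a)$. The
result is \'etale over $\mathbb G_m$. Its germ at zero is $\varphi^*\tau$
for some $\varphi$, which is the germ $\tau$. For $|y|$ slightly less than
$|a|^{q/n}$, every term of $f(a)$ except $wa^qy^{-n}$ is small. On such an
annulus the cover is a rescaled monomial germ of degree $n$.
\end{proof}

\section{Proof of the main theorem}

Let $G$ be nonabelian and simple, and let $m$ be the part of $|G|$ prime to
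$p$. Call a list of germs \emph{realizable} if it is the list of germs of a
connected $G$-cover of $\PP^1$, trivial germs being ignored. By (F1) and
(F2), a list of $n$ germs with tame class $x$ fills $[x^n]$. In particular,
we may add to a realizable list any $m$ germs with a common tame class.

Theorem~\ref{thm-fill} uses many copies of one germ, whereas the given
germs may all be different. The following proposition deals with this.

\begin{proposition}\label{prop-many}
For every $u_0$ there is $n_0$, depending only on $G$, $p$ and $u_0$, with
the following property. Let $x\in G$ have order prime to $p$, and let
$a\in\Z/m\Z$. Every list of $n_0$ nontrivial germs with jumps at most $u_0$
has a sublist $\cT$, of length congruent to $a$, such that $\cT\cup\{[x]\}$
is realizable.
\end{proposition}

\begin{proof}
First take a single nontrivial germ $\tau$. Pair it with the tame germ of
the generator $1$ of $\Z/m\Z$. The resulting inertia group normally
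generates $G\times\Z/m\Z$. By Theorem~\ref{thm-fill} and (F3), there is a
cover for this group with one germ $[(x,-a)]$ and with $n$ copies of the
paired germ. Its cyclic quotient shows that $n\equiv a\pmod m$. Its
$G$-quotient has germs $[x],\tau,\ldots,\tau$. To make it connected, put in
at unramified points several connected $I(\tau)$-covers having $m$ germs
$\tau$ each, conjugated so that their groups generate $G$. This preserves
$n$ modulo $m$.

The Katz--Gabber curves of the germs in question have bounded genus. Hence
there is a scheme $\cS$ of finite type over $\overline{\mathbb F}_p$
carrying a family of nontrivial actions on $\cO_\cS[[z]]$, with locally
constant group and ramification filtration, whose geometric fibres include
all these germs. For each $n_0$, the lists that violate the proposition
form a constructible subset of $\cS^{n_0}$. Suppose that it is never empty.
Passing to an ultraproduct, we obtain an algebraically closed field $k$ and
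an infinite sequence in $\cS(k)$ with no suitable sublist, for some fixed
$x$ and $a$.

Let $B\subset\cS_k$ be minimal among the closed subsets containing
infinitely many terms of the sequence. Then $B$ is irreducible, and for
every $n$ the $n$-tuples of terms in $B$ with distinct indices are dense in
$B^n$. Choose $b\in B(k)$, and take the cover constructed above with $n$
copies of the germ at $b$. Let $b_1,\ldots,b_n\in B(F)$ be integral points
reducing to $b$. The action at $b_i$ defines a cover of the open unit disc.
By (A2), it agrees near the boundary with the cover defined by $b$. We may
therefore substitute it in the $i$th residue disc. Such tuples
$(b_1,\ldots,b_n)$ are Zariski dense in $B^n$. So the constructible set of
tuples that are realizable together with $[x]$ contains a dense open subset
of $B^n$. It therefore contains a tuple from the sequence, a contradiction.
\end{proof}

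\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose first that $X=\PP^1$. There are finitely many choices of
$(Z,x,x_1,\ldots,x_n)$ in Proposition~\ref{prop-root} with $n\leq|G|$. For
each of them, fix a cover over $\overline{\mathbb F}_p$ as in that
proposition. Let $h$ bound the jumps of these covers. Take $u_0$ from
Proposition~\ref{prop-jump} and $n_0$ from Proposition~\ref{prop-many}, and
set
\[
 c=(u_0+1)\,|G|\,(|G|+1)\,n_0 .
\]

Suppose that one of the germs, say $\tau_1$, has $u(\tau_1)\geq u_0$. Group
the others by tame class. These groups fill tame germs $[x_1],\ldots,[x_n]$
with $n\leq|G|$. Let $Z$ and $x$ be attached to $\tau_1$ by
Proposition~\ref{prop-jump}, and take the cover fixed for
$(Z,x,x_1,\ldots,x_n)$. Its germ at infinity has a filling by $\tau_1$.
Replacing each germ by its filling realizes $\tau_1,\ldots,\tau_r$.

Otherwise $\delta(\tau_i)\leq u_0+1$ for every $i$, so some tame class
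occurs at least $(|G|+1)n_0$ times. Set aside the germs with this class.
The others fill tame germs $[x_1],\ldots,[x_n]$ with $n<|G|$. By
Proposition~\ref{prop-many}, choose from the germs set aside disjoint lists
$\cT_1,\ldots,\cT_n$ such that each $\cT_i\cup\{[x_i]\}$ is realizable.
Then choose a further realizable list $\cT_0$, of such a length that the
number of unused germs is divisible by $m$. By (F3) we can put the first
$n$ covers into the cover for $\cT_0$, at unramified points. Add the unused
germs in groups of $m$, and replace each $[x_i]$ by its filling. This
realizes $\tau_1,\ldots,\tau_r$.

Finally let $X$ be arbitrary. Take a connected cover of $\PP^1_F$ with the
given germs, and remove a small open disc over which it splits. What
remains is a connected cover of a closed disc that is trivial on a collar.
Identify this disc with a disc in $X_F$, and extend the cover trivially.
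The result is a connected $G$-cover of $X_F$ with exactly the given germs.
Specializing from $F$ to $k$ completes the proof.
\end{proof}

\end{document}
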